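\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\fA}{{\mathfrak{A}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cT}{{\mathcal{T}}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\Cl}{{\operatorname{Cl}}}
\newcommand{\PSL}{{\operatorname{L}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\SU}{{\operatorname{SU}}}
\newcommand{\Sp}{{\operatorname{Sp}}}
\newcommand{\tY}{{\widetilde Y}}
\let\eps=\epsilon

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Almost all words are surjective]{Almost all words are surjective on\\
 finite simple groups of large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shalev's conjecture predicts that a word which is not a proper power takes
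every value on every finite simple group of sufficiently large rank. We prove
this for almost all words, in any number $d\ge2$ of variables. More precisely,
it holds for each word that satisfies the small cancellation condition
$C'(1/100)$ and lies outside the derived subgroup of the free group. Such a word
is also surjective on the quasi-simple classical groups of large rank, and on
$\SL_n(k)$ for large $n$ and all fields $k$. For $C'(1/100)$ words inside the
derived subgroup we obtain surjectivity on all large alternating groups, and on
all classical groups of large rank over a given finite field.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:intro}

For a word $w$ in the free group $F=F_d$ and a group $G$, write $w(G)$ for the
set of values of $w$ on $G$. The purpose of this paper is to prove:

\begin{thm} \label{thm:generic}
 Let $d\ge2$. For almost all $w\in F_d$ there is an integer $r$ such that
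 $w(G)=G$ whenever $G$ is an alternating group of degree at least $r$ or a
 finite simple group of Lie type of rank at least $r$.
\end{thm}

Here ``almost all'' means that the proportion of such words among the reduced
words of length $L$ tends to $1$ as $L\to\infty$. The integer $r$ has to depend
on $w$, because the laws of a given finite group form a subgroup of finite index
in $F$.

The words are singled out by a condition which is easy to test. A \emph{piece} of
a cyclically reduced word $w\ne1$ is a word that can be read at two different
places in the cyclic words $w$ and $w^{-1}$. One says that $w$ satisfies
$C'(\lambda)$ if all pieces have length less than $\lambda|w|$. With this
convention proper powers are excluded.

\begin{thm} \label{thm:main}
 Let $w\in F$ be a cyclically reduced word satisfying $C'(1/100)$.
 \begin{enumerate}[\rm(a)]
  \item There is $n_0=n_0(w)$ with $w(\fA_n)=\fA_n$ for all $n\ge n_0$.
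  \item If $w\notin[F,F]$, there is $n_0=n_0(w)$ such that $w(G)=G$ whenever
   $n\ge n_0$ and $G$ is one of $\SL_n(q)$, $\SU_n(q)$, $\Sp_n(q)$,
   $\Omega^{(\pm)}_n(q)$, or $\SL_n(k)$ with $k$ an infinite field.
  \item If $w\in[F,F]$, the same holds for the finite groups in {\rm(b)}, with
   $n_0=n_0(w,q)$.
 \end{enumerate}
\end{thm}

Shalev originally conjectured that a word which is not a proper power is
surjective on all sufficiently large finite simple groups (see
\cite[Conj.~8.3]{BGG}). Jambor--Liebeck--O'Brien \cite{JLO} found
counterexamples among the groups $\PSL_2(q)$, and the conjecture is now stated
for groups of large rank, see \cite[Conj.~4.6]{Li}. Theorem~\ref{thm:generic}
establishes it for almost all words. We do not prove it for all words, and in
Theorem~\ref{thm:main}(c) we fall short of the conjectured uniformity in $q$.

Surjectivity is trivial when the exponent sums of $w$ are coprime. The principal
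non-trivial results concern words of a special shape. The commutator is
surjective on all finite non-abelian simple groups by
Liebeck--O'Brien--Shalev--Tiep \cite{LOST}. So is $x^my^m$ for $m$ a prime power,
by Guralnick--Malle \cite[Cor.~1.5]{GM}, and for $m$ a product of two prime
powers, by \cite{GLOST}. A product of two non-trivial words in disjoint sets of
variables is surjective on all large simple groups, by Larsen--Shalev \cite{LaS}
and Larsen--Shalev--Tiep \cite{LST}. In all these cases the problem can be
phrased in terms of products of conjugacy classes, and then Frobenius' character
formula applies. A typical word offers no such reduction. For arbitrary words,
Larsen--Shalev \cite{LaS} gave lower bounds for $|w(G)|$, and Schneider--Thom
\cite{ST} proved that in large rank $w(G)$ is $\eps$-dense in the Hamming or
rank metric.
\vskip 1pc

Our proof builds a solution of $w(g_1,\ldots,g_d)=g$ directly, in two steps.
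The first step finds an action of $F$ in which $w$ agrees with $g$ away from a
specified part of the underlying set or space. We split $g$ into summands which
are repeated many times and a remainder with small eigenspaces. The repeated
summands are obtained by twisting a finite action of the one-relator group
$\Gamma=F/\langle\!\langle w\rangle\!\rangle$ by a cochain. The idea of using
cochains and monomial matrices comes from Elkasapy--Thom \cite{ET} and
Schneider--Thom \cite{ST}. The remainder is handled by a Rokhlin lemma for
classical groups, proved with towers of several heights in the manner of
Ornstein--Weiss \cite{OW}.

The second step removes the error. We plant in the action a finite configuration,
the \emph{absorber}. It allows us to adjoin an extra summand and to change the
value of $w$ at will on the specified part, and nowhere else. The name and the
strategy are borrowed from extremal combinatorics \cite{RRS}. The absorber is
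made from variants of Wise's walls \cite{Wi}. That it fits into a \emph{finite}
action of $\Gamma$ rests on theorems of Wise, Agol and Haglund--Wise.
\vskip 1pc

Section~\ref{sec:pat} shows which configurations occur in finite actions of
$\Gamma$. The absorber is constructed in Section~\ref{sec:abs}.
Section~\ref{sec:tow} deals with elements having few cycles or small eigenspaces,
and the two theorems are deduced in Section~\ref{sec:proof}. Groups act on the
right throughout.

\section{Patterns} \label{sec:pat}

From now on $w=y_1^{\eps_1}\cdots y_L^{\eps_L}$ is cyclically reduced and
satisfies $C'(1/100)$. Here the $y_j$ are free generators of $F$, called
\emph{letters}, and $\eps_j=\pm1$. We discard letters that do not occur. If some
letter occurs just once, then $w$ is surjective on every group. So we may assume
that every letter is a piece, whence $L>100$. Put
$$P=\lceil L/100\rceil,\qquad D=3P.$$
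Then $P\ge2$, all pieces are shorter than $P$, and $L>50P$.

Let $u_j$ be the prefix of $w$ of length $j-1$ if $\eps_j=1$, and of length $j$
if $\eps_j=-1$. Suppose that the letters are evaluated in some group, and that
each $y$ is then replaced by $b_yy$. The value of $w$ changes to
\begin{equation} \label{eq:fox}
 \big(u_1b_{y_1}^{\eps_1}u_1^{-1}\big)\cdots
 \big(u_Lb_{y_L}^{\eps_L}u_L^{-1}\big)\,w .
\end{equation}

\subsection{Sparse patterns}
A \emph{pattern} consists of a set of \emph{cells} and a set of \emph{joints},
with the following data. Each joint $e$ has a letter. A \emph{passage} is a pair
$(e,j)$ such that $y_j$ is the letter of $e$, and $j$ is its \emph{position}.
Each passage is assigned to a cell $T(e,j)$. The pattern is \emph{sparse} if the
positions of any two distinct passages of one cell are at distance at least $D$
in $\ZZ/L$.

A \emph{copy} of a sparse pattern in an $F$-set is a family of distinct points
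$p_T$, one for each cell, such that for each joint $e$ the point
$p_e:=p_{T(e,j)}u_j$ does not depend on $j$. Thus $e$ corresponds to an edge of
the Schreier graph, and this is the $j$th edge of the path spelling $w$ from
$p_{T(e,j)}$. Two copies are \emph{disjoint} if they share no point $p_T$.

The \emph{incidence graph} has the cells and joints as vertices, and for each
passage an edge from $T(e,j)$ to $e$ labelled $u_j$. The pattern \emph{lies over}
a normal subgroup $K_0$ of $F$ if the labels of all closed paths belong to $K_0$.

To a sparse pattern we attach a graph $Y$ with edges labelled by letters. For each
cell take a polygon which spells $w$ from a base vertex. For each joint $e$,
identify the $j$th edges of the polygons $T(e,j)$ as directed labelled edges. Then
fold, that is, identify edges with the same label and the same initial or the same
terminal vertex for as long as possible. Edges that take part in no identification
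are called \emph{private}. The universal cover of the incidence graph (taken
componentwise) defines another sparse pattern. Its graph $\tY$ is a regular cover
of $Y$.

\begin{lem} \label{lem:fold}
 The following hold in $Y$ and in $\tY$.
 \begin{enumerate}[\rm(a)]
  \item Between cyclically consecutive passages of a polygon there are at least
   $P$ consecutive private edges. The base vertices of different polygons are
   different.
  \item A path of length at least $2P$ which spells the subword at a given place
   of the cyclic word $w^{\pm1}$ runs along a polygon, at that place.
 \end{enumerate}
\end{lem}

\begin{proof}
Two passages of a joint $e$ have different positions, so the corresponding arcs
are folded together along a piece. Hence folding at $e$ affects at most $P-2$
edges on either side of a passage. As $D=3P$, the foldings at different passages
of a polygon are separated by more than $P$ private edges. In a folded graph a
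path is determined by its origin and its label, so two polygons with the same base
vertex would coincide. This proves (a).

It suffices to prove (b) in $\tY$. If $P$ consecutive edges of the path lie on one
polygon, then the places agree, since pieces are shorter than $P$. The whole path
then follows that polygon. Otherwise, by (a), the path lies in the union of the
arcs of length $4P+1$ centred at the passages of a single joint. This union is a
tree, and the arcs have an edge in common. So the path is covered by two of the
arcs and is shorter than $2P$, a contradiction.
\end{proof}

Assume for the moment that the pattern is finite and connected. Fix a cell and a
lift of it, and map $\tY$ to the Cayley graph of $\Gamma$, preserving labels and
sending the base vertex of the lifted cell to $1$. The fundamental group $\Pi$ of
the incidence graph acts freely and cocompactly on $\tY$. Reading labels gives
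homomorphisms $\Pi\to F\to\Gamma$, for which our map is equivariant. The next
proof is the usual argument with missing shells.

\begin{lem} \label{lem:convex}
 The graph $\tY$ embeds as a convex subgraph of the Cayley graph. Hence $\Pi$ maps
 isomorphically onto a quasiconvex subgroup $H$ of $\Gamma$, and the base vertices
 form a copy of the pattern in $H\backslash\Gamma$.
\end{lem}

\begin{proof}
We use \cite[Thm.~9.4]{MW}. A reduced disc diagram over a $C(6)$ presentation is a
single vertex, a single $2$-cell, a ladder with a spur or shell at each end, or
it has at least three spurs or shells. Here a shell is a $2$-cell bounded by an arc
of the boundary path and at most three pieces. A ladder is a chain of $2$-cells
and edges in which only consecutive members meet.

Let $a,b$ be vertices of $\tY$ and $\gamma$ a geodesic between their images.
Choose a path $\eta$ in $\tY$ from $a$ to $b$ and a diagram between $\eta$ and
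$\gamma$, minimizing first the area and then the length of $\eta$. No $2$-cell
contains a subpath of $\eta$ of length $2P$. Indeed, by Lemma~\ref{lem:fold}(b)
we could then lead $\eta$ around the other side of a polygon and remove the cell.
No $2$-cell contains a subpath of $\gamma$ longer than $L/2$, and both paths are
reduced. So spurs and shells occur only at the two corners. The diagram is thus a
vertex, a $2$-cell, or a ladder joining the corners. Any $2$-cell would be bounded
by at most two pieces and subpaths of $\eta$ and $\gamma$, giving
$L<2P+2P+L/2$. This is false, so the area is $0$ and $\eta$ maps to $\gamma$.
The assertions follow.
\end{proof}

\subsection{Finite actions}
The group $\Gamma$ is hyperbolic. It acts properly and cocompactly on a CAT(0)
cube complex by Wise \cite{Wi}. So by Agol \cite[Thm.~1.1]{Ag} it has a normal
subgroup $\Gamma_0$ of finite index which is the fundamental group of a compact
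special cube complex. By Haglund--Wise \cite[\S\S6--7]{HW}, every quasiconvex
subgroup of $\Gamma_0$ is a retract of a subgroup of finite index, and is closed
in the profinite topology.

\begin{lem} \label{lem:sep}
 Let $H\le\Gamma$ be quasiconvex. Then $H$ is an intersection of subgroups of
 finite index, and each homomorphism $\chi:H\to\ZZ$ extends to a subgroup of
 finite index in $\Gamma$.
\end{lem}

\begin{proof}
The subgroup $H_0=H\cap\Gamma_0$ is closed, hence so is $H$. Let $N$ be a normal
subgroup of finite index in $\Gamma$, contained in a subgroup that retracts onto
$H_0$. Then $\chi|_{H_0}$ extends to $H_0N$. Averaging over $H/H_0$ gives an
$HN$-invariant extension $H_0N\to\QQ$, and this extends to $HN$ by transfer. The
result agrees with $\chi$ on $H_0$ and hence on $H$. Now pass to the preimage of
$\ZZ$.
\end{proof}

\begin{prop} \label{prop:finite}
 Let $m\ge0$ be an integer, with $m>0$ if $w\in[F,F]$. There is a normal subgroup
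 $K_0$ of finite index in $F$ with the following property. For every finite sparse
 pattern $\cP$ over $K_0$ there are a finite $F$-set $\Lambda$ and an action
 $$(p,i)y=(py,\,i+\theta(p,y))$$
 of $F$ on $\Lambda\times\ZZ/m\ZZ$ such that
 \begin{enumerate}[\rm(a)]
  \item $(p,i)w=(p,i+1)$ for all $p$ and $i$; and
  \item $\Lambda\times\ZZ/m\ZZ$ contains a copy of $\cP$ whose points $p_T$ have
   distinct first coordinates.
 \end{enumerate}
\end{prop}

\begin{proof}
There is a quotient of $F$ in which $w$ generates a central subgroup
$\ZZ/m\ZZ$ of finite index. For $m=0$, take a suitable infinite cyclic quotient.
For $m>0$, take the first lower central quotient in which $w\ne1$. There $w$ is
central of infinite order. Factor out $w^m$ and use that finitely generated
nilpotent groups are residually finite. Let $K_0$ be the preimage of
$\langle w\rangle$ and $\theta_0:K_0\to\ZZ/m\ZZ$ the induced map. It takes the
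value $1$ on all conjugates of $w$.

By taking disjoint unions we may assume that $\cP$ is connected. By
Lemma~\ref{lem:convex} we can regard $\Pi$ as a subgroup of $K_0$ which maps
isomorphically onto $H$. Since $H$ is free, $\theta_0|_\Pi$ lifts to a
homomorphism $H\to\ZZ$. Lemma~\ref{lem:sep} now yields a subgroup $K$ of finite
index in $K_0$, containing $\Pi$ and all conjugates of $w$, with two properties.
The points $p_T$ remain distinct in $\Lambda=K\backslash F$. Moreover there is a
homomorphism $\psi:K\to\ZZ/m\ZZ$ which kills all conjugates of $w$ and agrees with
$\theta_0$ on $\Pi$. The action of $F$ on the cosets of
$\ker(\theta_0|_K-\psi)$ has the stated form and satisfies (a). It satisfies (b)
because this kernel contains $\Pi$.
\end{proof}

\section{The absorber} \label{sec:abs}

\subsection{Spaces}
We treat all our groups together. Fix one of the following meanings of the word
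\emph{space}:
\begin{enumerate}[(1)]
 \item a finite set;
 \item a finite dimensional vector space over a given field $k$;
 \item a finite dimensional vector space over a given finite field $k$ with a
  non-degenerate form of a given kind: alternating, hermitian, or quadratic with
  non-degenerate polar form.
\end{enumerate}
Accordingly $\oplus$ denotes disjoint union, direct sum or orthogonal sum, and $E$
denotes a point, a line or a hyperbolic plane. The dimension of a set is its
cardinality. Given a decomposition into summands, an automorphism is
\emph{supported} on a sum $S$ of some of them if it preserves $S$ and is the
identity on the others.

Let $\nu$ be the sign in case (1). Otherwise let it be the determinant, together
with the spinor norm for quadratic forms in odd characteristic, and the Dickson
invariant for quadratic forms in characteristic~$2$. Write $\Cl(V)$ for the kernel
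of $\nu$ on $\Aut(V)$. The groups in Theorem~\ref{thm:main} are of this form. We
need three facts.
\begin{enumerate}[(F1)]
 \item We have $\nu(g\oplus g')=\nu(g)\nu(g')$, and the image of $\nu$ is the same
  abelian group for all $V$ with $\dim V\ge2$.
 \item Isomorphic summands can be cancelled. If $\dim Z<\dim U$, then $Z$ is
  isomorphic to a summand of $U$.
 \item If $\dim V\ge30$, every element of $\Cl(V)$ is a commutator in $\Aut(V)$.
\end{enumerate}
The first two are standard. The third is due to Ore \cite{Or}, R.~C.~Thompson
\cite{Th} and Liebeck--O'Brien--Shalev--Tiep \cite{LOST,LOST2}.

\subsection{The pattern}
Let $K_0$ be a normal subgroup of finite index in $F$. The \emph{wall} is the
following pattern. Its cells are the pairs $(j,f)$ with $j\in\ZZ/L$ and
$f\in F/K_0$. Its joints with letter $y$ are the triples $(y,\sigma,f)$ with
$\sigma=\pm1$. The passage of $(y_j,\sigma,f)$ at position $j$ has \emph{sign}
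$\sigma\eps_j$. It is assigned to $(j,fu_j^{-1})$ if its sign is positive, and to
$(j-2D,fu_j^{-1})$ otherwise. So the wall lies over $K_0$, and the cell $(j,f)$
has exactly two passages, a positive one at $j$ and a negative one at $j+2D$.

To \emph{attach a handle at $t$} to a cell $T$ of a pattern, add two new walls, and
merge $T$ with the cell $(t,1)$ of the first and the cell $(t+D,1)$ of the second.
This gives $T$ four new passages, at $t$, $t+D$, $t+2D$ and $t+3D$.

Since $3(5D+1)<L$, we can choose $t_1<t_2<t_3$ such that the integer intervals
$I_a=[t_a-D,t_a+4D]$ are disjoint and contained in $[1,L]$. The \emph{absorber}
over $K_0$ is built as follows.
\begin{enumerate}[(i)]
 \item Take one joint $e_y$ for each letter $y$, and cells $s_1,\ldots,s_L$ with
  $T(e_{y_j},j)=s_j$.
 \item Add $|I_2|=5D+1$ further cells, the \emph{buffers}.
 \item For $a=1,2,3$, attach a handle at $t_a$ to each buffer, and to each $s_j$
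  with $j\le t_a-D$ or $j>t_a+4D$.
\end{enumerate}
This pattern is finite and sparse. It lies over $K_0$, as its incidence graph
arises from a forest by attaching walls at single vertices.

Let $F$ act on a space $M$, permuting the summands of some decomposition. We call
$M$ \emph{absorbing with fibre $U$} if for each cell $T$ of some absorber we are
given an isomorphism $\iota_T$ from $U$ onto a sum $U_T$ of these summands, such
that different cells use different summands, and
$\iota_e:=\iota_{T(e,j)}u_j$ is independent of $j$ for each joint $e$. Different
joints with the same letter then use different summands too. The \emph{marked
part} of $M$ is
$$W=U_{s_1}\oplus\cdots\oplus U_{s_L}.$$

\begin{prop} \label{prop:absorb}
 Let $M$ be absorbing with fibre $U$ and marked part $W$, and let $Z$ be a space
 with $2\le\dim Z<\dim U$, on which $F$ acts trivially. Put $V=M\oplus Z$. If
 $g\in\Cl(V)$ and $w^{-1}g$ is supported on $W\oplus Z$, then $g\in w(\Cl(V))$.
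\end{prop}

\begin{proof}
The set $w(\Cl(V))$ is invariant under conjugation by $\Aut(V)$. So we may assume
instead that $g=cw$ with $c$ supported on $W\oplus Z$.

We first link $Z$ to $M$. By (F2) we can write $U=U'\oplus U''$ with
$U'\cong Z$. Put $U'_j=U'\iota_{s_j}$. For each letter $y$ let $b_y$ be an
involution that interchanges $Z$ and $U'\iota_{e_y}$ and is supported on their
sum. By (F1) we can redefine the action of $y$ on $Z$ so that $b_yy\in\Cl(V)$.
This does not affect the form $g=cw$. By \eqref{eq:fox} the value of $w$ at the
elements $b_yy$ is
$$w_1=r_1\cdots r_Lw,$$
where $r_j$ interchanges $Z$ and $U'_j$ and is supported on their sum. Hence
$g=c'w_1$, where $c'\in\Cl(V)$ is supported on $W\oplus Z$.

Next we use the handles. Let $\cT_a$ be the set of cells to which a handle was
attached at $t_a$, and
$X_a=\bigoplus_{T\in\cT_a}U_T\cong U^{\cT_a}$. Let $c_a\in\Cl(X_a)$ be arbitrary.
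There are more than $30$ buffers, so
$c_a=\alpha_a\beta_a\alpha_a^{-1}\beta_a^{-1}$ by (F3). A joint $(y,\sigma,f)$
occurs once in the first wall of each handle at $t_a$. The corresponding maps
$\iota_e$ identify a summand of $M$ with $U^{\cT_a}$, and we let
$\alpha_a^\sigma$ act on it. Do likewise with $\beta_a^\sigma$ in the second
walls. Let $b_y'$ be the product of $b_y$ and all these maps for the joints with
letter $y$. The factors have disjoint supports. The contributions of $\sigma=1$
and $\sigma=-1$ to $\nu$ cancel, so $b_y'y\in\Cl(V)$.

Now apply \eqref{eq:fox} to the $b_y'$. Take a cell of the first wall that was not
merged. On the sum of its fibres, over all handles at $t_a$, only two factors act
non-trivially. They act as $\alpha_a$ and $\alpha_a^{-1}$, so they cancel. The
same holds for the second wall. On $X_a$ the handles at $t_a$ contribute
$\alpha_a,\beta_a,\alpha_a^{-1},\beta_a^{-1}$, in this order, at positions between
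$t_a$ and $t_a+3D$. The $r_j$ at these positions are supported away from $X_a$.
So with $R_a=r_1\cdots r_{t_a}$, the value of $w$ at the elements $b_y'y$ is
$$\tilde c_1\tilde c_2\tilde c_3\,w_1,\qquad\text{where }
  \tilde c_a=R_ac_aR_a^{-1}.$$

The map $R_a$ permutes $Z,U_1',\ldots,U'_{t_a}$ cyclically in this order, and it
is supported on their sum. Let $X$ be the sum of the fibres over the buffers. Then
$R_a$ maps
$$S_a=Z\oplus X\oplus\bigoplus_{j\notin I_a}U_{s_j}$$
into $X_a$. So $\tilde c_a$ can be any element of $\Cl(V)$ supported on $S_a$.

By (F1) there is $\tau\in\Cl(V)$ which interchanges $X$ and
$\bigoplus_{j\in I_2}U_{s_j}$ and is supported on their sum. It is supported on
$S_1$ and on $S_3$, while $\tau^{-1}c'\tau$ is supported on
$(W\oplus Z)\tau=S_2$. With $\tilde c_1=\tau$,
$\tilde c_2=\tau^{-1}c'\tau$ and $\tilde c_3=\tau^{-1}$ we obtain the value
$c'w_1=g$.
\end{proof}

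\section{Elements with small eigenspaces} \label{sec:tow}

The \emph{width} of $g\in\Aut(V)$ is its number of cycles if $V$ is a set.
Otherwise it is the largest dimension of an eigenspace over the algebraic closure
of $k$. We show that elements of small width are in the position required by
Proposition~\ref{prop:absorb}.

\subsection{A marked $F$-set}
Here we use the absorber over $K_0=F$. Given disjoint copies of it in an $F$-set,
we call their points $p_{s_j}$ \emph{marks}.

\begin{lem} \label{lem:block}
 There is a finite $F$-set $B$ with a family of disjoint copies of the absorber,
 such that every cycle of $w$ contains a mark and some mark is mapped to a mark by
 $w$.
\end{lem}

\begin{proof}
We first obtain many copies and few cycles. Let $Y$ be the graph of the absorber.
Extend it to a Schreier graph by attaching infinite trees, and keep the part within
distance $P$ of $Y$. Then add edges between leaves so as to complete the partial
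permutations to a finite $F$-set $B_0$. Call the edges added last \emph{special}.
In each polygon also declare one private edge special, chosen on the arc from the
last passage round to the first. Let $\Phi$ be the free group on the special
edges.

Every cycle of $w$ on $B_0$ spells a non-trivial element of $\Phi$. If its path
lies in $Y$, it is a polygon by Lemma~\ref{lem:fold}(b), and the claim is clear.
Otherwise it uses some of the edges added last, and we claim that it spells a
cyclically reduced word in these. If not, then between such an edge and its inverse
the path would descend from a leaf to $Y$ and return along the same $P$ edges. This
gives a piece of length $P$, which is impossible.

Choose a finite quotient $Q$ of $\Phi$ in which all these elements have large
order. Form the corresponding cover $B_0\times Q$, in which a special edge
multiplies the second coordinate by its image in $Q$. The arcs of polygons from the
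first passage to the last avoid the special edges. So the cover contains $|Q|$
disjoint copies of the absorber, and all points above the $p_{s_j}$ are marks. By
the choice of $Q$ we can arrange that $w$ has no fixed point, and that its number
of cycles is less than $|Q|/\big((L+1)(2L+1)\big)$. Call two copies
\emph{adjacent} if $w^{\pm1}$ maps a mark of one to a mark of the other. Each copy
is adjacent to at most $2L$ copies, and not to itself.

Fix a letter $y$. Choose an edge labelled $y$ on the path of each cycle, and let
$f_1,\ldots,f_l$ be the distinct edges so chosen. Call a copy \emph{damaged} if a
path spelling $w$ from one of its points $p_T$ uses some $f_i$. At most $Ll$ copies
are damaged. So we can choose greedily $l+1$ pairwise non-adjacent copies, none of
which is damaged or adjacent to a damaged one. For $i\le l$, interchange the
terminal vertices of $f_i$ and of the edge $e_y$ of the $i$th chosen copy. Let $B$
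be the resulting $F$-set. Discard the damaged copies and these $l$ copies. The
others are still copies in $B$.

No old cycle survives, so the path of each cycle of $w$ on $B$ uses an altered
edge. It therefore follows the initial or the final part of an old path spelling
$w$ from a point $p=p_{s_j}$ of one of the $l$ copies. Hence the cycle contains one
of the old points $pw^{-1}$ and $pw$. These belong to adjacent copies, so they are
still marks. Finally, the last chosen copy and all copies adjacent to it are
retained, which gives two consecutive marks.
\end{proof}

\subsection{A Rokhlin lemma}

\begin{lem} \label{lem:rokhlin}
 For all $h\ge1$ and $\delta>0$ there is $\eps>0$, independent of the field, with
 the following property. If $\dim V=n$ and $g\in\Aut(V)$ has width at most
 $\eps n$, then
 $$V=C\oplus X\oplus Xg\oplus\cdots\oplus Xg^{h-1},$$
 where $X$ is a sum of copies of $E$, $\dim C\le\delta n$, and
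 $(C\oplus Xg^{h-1})g=C\oplus X$.
\end{lem}

\begin{proof}
For sets, cut the cycles into runs of length $h$. Fewer than $h\eps n$ points
remain.

For vector spaces, $V$ is a sum of at most $\eps n$ cyclic subspaces. Cut a basis
$v,vg,vg^2,\ldots$ of each into runs of length $h$, followed by a last run of length
between $1$ and $h$. Let $C_0$ be spanned by the last runs and $X_0$ by the first
vectors of the other runs. Then $V=C_0\oplus\bigoplus_{i<h}X_0g^i$ and
$X_0g^h\le X_0+C_0$. Choose $X_1\le X_0$ of dimension at most $h\dim C_0$ with
$C_0g\le C:=C_0\oplus\bigoplus_{i<h}X_1g^i$, and let $X$ be a complement to $X_1$
in $X_0$. Then $(C\oplus Xg^{h-1})g\le C\oplus X$, and equality holds by
dimensions. Also $\dim C\le(h+h^3)\eps n$.

Now let $V$ carry a form. The last condition is then automatic, by taking
orthogonal complements. Let $\mu\ge1$ be the width of $g$. A \emph{tower of height
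$l$} is a sequence of pairwise orthogonal hyperbolic planes
$E_0,E_0g,\ldots,E_0g^{l-1}$. We claim:
\begin{equation} \label{eq:claim}
 \parbox{0.85\textwidth}{\it Let $Y\le V$ be non-degenerate of dimension $r$, with
 $\dim(Y\cap Yg)\ge r-\beta$. If $r\ge12l(\beta+\mu)$, then $Y$ contains a tower of
 height $l$.}
\end{equation}
The subspace $Y_s=\bigcap_{|i|\le s}Yg^i$ has codimension at most $2s\beta$ in $Y$.
Consider the singular vectors $v\in Y_{2l}$ with $(v,vg^i)=0$ for $0<i<2l$. They
are defined by at most $2l$ homogeneous quadratic equations over $k$, or by at most
$4l$ over the subfield of index $2$ in the hermitian case. By Warning's second
theorem \cite{War}, a solvable system of total degree $e$ in $s$ variables over a
field with $q$ elements has at least $q^{s-e}$ solutions. So there are at least
$|k|^{r-4l\beta-4l}$ such vectors.

There are fewer than $|k|^{4l}$ non-zero Laurent polynomials $f$ with exponents in
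$(-2l,2l)$, and each has $\dim\ker f(g)\le4l\mu$. Also
$\dim(Y\cap Y_l^\perp)\le2l\beta$. So fewer than $|k|^{4l+4l\mu+2l\beta}$ vectors
$v\in Y_{2l}$ satisfy $vf(g)\in Y_l^\perp$ for some such $f$. By the bound on $r$,
one of our vectors $v$ does not. Hence there is $u\in Y_l$ with $(u,v)=1$ and
$(u,vg^i)=0$ for $0<|i|<2l$. Put
$$u'=u-\sum_{0\le j<l}c_jvg^j\in Y_l.$$
Then $(u',u'g^i)=(u,ug^i)-c_i(v,u)$ for $0<i<l$, and we choose $c_i$ to make this
zero. We choose $c_0$ so that $u'$ is singular. As $(u',vg^i)=(u,vg^i)$ for
$|i|<l$, the plane $E_0=\langle u',v\rangle$ proves \eqref{eq:claim}.

For integers $A,J$ to be chosen, put $h_j=hA^{J-j}$. At stage $j=1,\ldots,J$, add
towers of height $h_j$, orthogonal to all earlier towers, for as long as possible.
Let $Y$ be the orthogonal complement of all towers after stage $j$, and
$r_j=\dim Y$, with $r_0=n$. In \eqref{eq:claim} we may take for $\beta$ twice the
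number of towers, so $\beta\le(r_{j-1}-r_j)/h_j+n/(Ah_j)$. No further tower of
height $h_j$ exists, whence
$$r_j<12(r_{j-1}-r_j)+12n/A+12h_1\eps n.$$
By induction $r_J\le\big((12/13)^J+12/A+12h_1\eps\big)n$. This is at most
$\delta n$ if $J$ and $A$ are large and then $\eps$ is small. It remains to cut all
towers into towers of height $h$.
\end{proof}

\begin{prop} \label{prop:narrow}
 There is $\eps=\eps(w)>0$ with the following property. Let $\dim V>0$ and let
 $g\in\Aut(V)$ have width at most $\eps\dim V$. Then there are a decomposition
 $V=M\oplus Z$ and an action of $F$, trivial on $Z$, such that $M$ is absorbing
 with fibre $U$ and marked part $W$, $2\le\dim Z<\dim U$, and $w^{-1}g$ is
 supported on $W\oplus Z$.
\end{prop}

\begin{proof}
Let $B$ be as in Lemma~\ref{lem:block} and $b=|B|$. Apply Lemma~\ref{lem:rokhlin}
with $h=2b^2$ and $\delta=1/(2b)$. Since $n=\dim V\ge1/\eps$, we may assume that
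$n$ is large by decreasing $\eps$.

Let $M$ be the sum of $l$ copies of the permutation space $E^B$, where $l$ is
maximal with $\dim M\le n-2$. By (F2) there is a space $Z$ with
$M\oplus Z\cong V$, and $2\le\dim Z<2b+2$. Taking all copies of the absorber
together, $M$ is absorbing with a fibre of dimension at least $l>\dim Z$. Its marked
part $W$ is the sum of the copies of $E$ at the marks.

Cut the cycles of $w$ on the $l$ copies of $B$ just before each mark. This gives
runs of length at most $b$, each beginning with its only mark. At least $l$ runs
have length $1$. So the others, which we call long, have total length at most
$(1-1/b)\,n/\dim E$.

Lemma~\ref{lem:rokhlin} provides at least $(1-\delta)n/(h\dim E)$ sequences
$E_0,E_0g,\ldots,E_0g^{h-1}$ of summands of $V$ isomorphic to $E$. Place the long
runs one after another along these sequences. Fewer than $b$ places are lost in
each sequence, and $(1-\delta)(1-b/h)>1-1/b$, so all long runs fit. This
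identifies their sum with a summand of $V$, in such a way that $w$ and $g$ agree on
every term of a run but the last. By (F2) we can identify the sum of $Z$ and the
runs of length $1$ with the sum of $C$ and the unused places.

Now $w^{-1}g$ is the identity on all unmarked copies of $E$. Both $w$ and $g$ map
the sum of $Z$ and the last terms of all runs onto $W\oplus Z$. For $g$ this follows
from $(C\oplus Xg^{h-1})g=C\oplus X$. So $w^{-1}g$ is supported on $W\oplus Z$.
\end{proof}

\section{Alternating and classical groups} \label{sec:proof}

Any pair $(V,g)$ with $g\in\Aut(V)$ is a sum of indecomposable pairs. We need two
facts about these. An indecomposable pair has width at most $2$. The number of
isomorphism types of indecomposable pairs of a given dimension (and, for vector
spaces with or without a form, having a given eigenvalue) is bounded in terms of the
dimension alone. For sets this is clear, and for vector spaces it is the rational
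canonical form. For forms it follows from the classification of isometries, see
Wall \cite{Wa} and Huppert \cite{Hu}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\eps$ be as in Proposition~\ref{prop:narrow}, and call a space \emph{small} if
its dimension is at most $4/\eps$. If $w\notin[F,F]$, put $m=0$. Otherwise we are
dealing with sets or with a fixed finite field, and we let $m>0$ be a common multiple
of the orders of all automorphisms of small spaces. Take $K_0$ from
Proposition~\ref{prop:finite}, apply that proposition to the absorber over $K_0$,
and put $N=|\Lambda|$.

Let $g\in\Cl(V)$, where $n=\dim V\ge2$, and decompose $(V,g)$ into
indecomposables. Set two of them aside, or the only one if there is just one. Among
the others, collect isomorphic small summands in batches of $N$ for as long as
possible. This gives
$$V=U^{N}\oplus V_2,\qquad g=g_1^{\oplus N}\oplus g_2,$$
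where $g_1^m=1$, $\dim V_2\ge2$, and each small type occurs at most $N+1$ times among
the summands of $V_2$. By the two facts above, $g_2$ has width at most
$\frac12\eps\dim V_2+c$, where $c$ depends only on $\eps$ and $N$.

Let $F$ act on $M_1=U^N=\bigoplus_{p\in\Lambda}U_p$ so that $y$ maps $U_p$ to
$U_{py}$ by $g_1^{\theta(p,y)}$. By Proposition~\ref{prop:finite}(a), $w$ acts as
$g_1^{\oplus N}$. If the copy in Proposition~\ref{prop:finite}(b) has points
$(p_T,i_T)$, then the maps $\iota_T=g_1^{i_T}:U\to U_{p_T}$ make $M_1$ absorbing
with fibre $U$.

Suppose first that $\dim V_2<2c/\eps$. Once $n\ge(N+1)\,2c/\eps$ we have
$\dim U>\dim V_2$. So Proposition~\ref{prop:absorb} applies with $M=M_1$ and
$Z=V_2$, and $g\in w(\Cl(V))$.

Otherwise $g_2$ has width at most $\eps\dim V_2$. Write $V_2=M_2\oplus Z$ as in
Proposition~\ref{prop:narrow}. The space $M=M_1\oplus M_2$ is absorbing, with the
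absorber, fibre and marked part $W$ of $M_2$, and $w^{-1}g$ is supported on
$W\oplus Z$. Again Proposition~\ref{prop:absorb} gives $g\in w(\Cl(V))$.

The bound on $n$ depends only on $w$ and $m$. As $m$ depends on the field only in
case (c), all three parts follow.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
For each $\lambda>0$, the cyclic reduction of almost every word satisfies
$C'(\lambda)$, see \cite{AO}. The probability that a reduced word of length $L$ has
all exponent sums zero tends to $0$. Conjugate words have the same values, so parts
(a) and (b) of Theorem~\ref{thm:main} apply to almost all words. Finally, a finite
simple group of Lie type of rank greater than $8$ is a quotient of one of the groups
in (b), and surjectivity passes to quotients.
\end{proof}

\begin{rem}
For $w\in[F,F]$, Proposition~\ref{prop:finite} fails with $m=0$. Indeed, the sum of
$\theta$ along the paths spelling $w$ from all points of $\Lambda$ would be both $0$
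and $|\Lambda|$. This is the only reason why the bound in
Theorem~\ref{thm:main}(c) depends on $q$.
\end{rem}

\end{document}
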